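\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\os}{\mathsf s}
\newcommand{\oex}{\mathsf e}
\newcommand{\lk}{\lesssim_\kappa}
\newcommand{\lL}{\lesssim_L}

\begin{document}

\title[A counterexample to Leray's flux problem on surfaces]{A counterexample to Leray's flux problem for the Navier--Stokes system on compact Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
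We show that Leray's flux problem has a negative answer on Riemannian surfaces. Every closed surface carries a smooth metric, an annular domain and smooth data with zero total flux for which the Dirichlet problem for the stationary Navier--Stokes system has no weak solution. For an arbitrarily close force, the solutions form an unbounded straight line. Hence the planar existence theorem of Korobkov, Pileckas and Russo does not extend to surfaces, and the a priori estimate behind it fails on manifolds of every dimension greater than one.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact Riemannian manifold without boundary, and let $\Omega\subset M$ be a smooth domain with boundary components $\Gamma_1,\dots,\Gamma_n$ and outward unit normal ${\bf n}$. A steady viscous incompressible flow in $\Omega$ is described by the Dirichlet problem for the \emph{Navier--Stokes system}
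\begin{equation}\label{NS}
{\bf L}{\bf u}+\nabla_{\bf u}{\bf u}+\operatorname{grad}p={\bf f},\quad \operatorname{div}{\bf u}=0\ \text{ in }\Omega,\qquad {\bf u}={\bf a}\ \text{ on }\partial\Omega .
\end{equation}
Here ${\bf L}=2\Def^*\Def$, where $\Def$ is the deformation operator (cf.\ \cite{EM,MT}). The divergence theorem imposes the condition
\begin{equation}\label{flux}
\sum_{j=1}^n\int_{\Gamma_j}\langle{\bf a},{\bf n}\rangle=0 .
\end{equation}
\emph{Leray's flux problem} asks whether \eqref{flux} is also sufficient for the solvability of \eqref{NS}, with no restriction on the size of the data.

In the Euclidean setting, Leray \cite{Le} proved existence when each term of \eqref{flux} vanishes. Takeshita \cite{Ta} showed that the extension inequality used in the classical proof can fail for nonzero fluxes (see also \cite{Ga}). This obstructs a method, but does not disprove existence. Amick \cite{Am} allowed arbitrary fluxes in symmetric plane domains. Russo and Starita \cite{RS} treated boundary data close to harmonic gradients, for all fluxes outside a possible countable exceptional set. Korobkov, Pileckas and Russo \cite{KPR} then solved the problem affirmatively for all bounded plane $C^2$ domains and for axially symmetric flows in space. Galdi and Yamamoto \cite{GY} obtained a planar analogue with slip conditions, and Zhang \cite{Zh} has recently extended \cite{KPR} to Lipschitz domains and data in the energy class.

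On compact manifolds, Mitrea and Taylor \cite{MT} and Dindo\v s and Mitrea \cite{DM} developed the theory of the Stokes system in Lipschitz domains and applied it to the Navier--Stokes equations. Kohr, Mikhailov and Wendland \cite{KMW} solved transmission problems for the Navier--Stokes and Darcy--Forchheimer--Brinkman systems in dimensions two and three, assuming a total flux condition and smallness of the data. In view of \cite{KPR}, it is natural to expect that at least the basic problem \eqref{NS} needs no smallness assumption on a surface.

The aim of this paper is to disprove that expectation. We construct a smooth metric on an annulus $\Omega$, smooth solenoidal fields ${\bf A}$ and ${\bf v}\ne0$ with ${\bf v}|_{\partial\Omega}=0$, and smooth forces ${\bf f}_\varepsilon$ depending affinely on $\varepsilon$. For ${\bf a}={\bf A}|_{\partial\Omega}$ and ${\bf f}={\bf f}_0$, the weak solutions of \eqref{NS} are exactly the fields ${\bf A}+t{\bf v}$, $t\in\mathbb R$. \emph{For small $\varepsilon\neq0$ there is no weak solution at all} (see Theorem \ref{main}). No symmetry or size restriction is placed on the solutions. To our knowledge, this is the first counterexample to solvability of \eqref{NS} under \eqref{flux}. The metric is specially designed, and we make no claim about Euclidean domains in dimension three.

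The annulus consists of two wide bulges joined by a neck, and it ends in two very short circles. Section \ref{sec:con} shows that a small non-symmetric deformation allows the through-flow to sustain a rotation ${\bf v}$ of any amplitude. Section \ref{sec:apriori} shows that every solution is close to the line ${\bf A}+\mathbb R{\bf v}$. For this we test the equation with functions of the stream function, an idea which goes back to the Prandtl--Batchelor theory \cite{Ba}. Section \ref{sec:non} proves uniqueness near that line, uniformly in $t$. There we divide the stream function by the velocity profile. Quotients of this kind were used in boundary layer theory by Guo and Nguyen \cite{GN} and by Gao and Zhang \cite{GZ}. For uniform local uniqueness of Poiseuille flows, obtained by other means, see \cite{SWX}.

\section{Preliminaries}

\subsection{Weak solutions and stream functions}
A \emph{weak solution} of \eqref{NS} is a solenoidal ${\bf u}\in H^1(\Omega)$ with trace ${\bf a}$ such that
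\[
\int_\Omega\big(2\langle\Def{\bf u},\Def{\bf w}\rangle+\langle\nabla_{\bf u}{\bf u}-{\bf f},{\bf w}\rangle\big)\,d{\rm Vol}=0
\]
for all solenoidal ${\bf w}\in H^1_0(\Omega)$. In dimension two, weak solutions with smooth data are smooth up to the boundary, by elliptic regularity for the Stokes system \cite{ADN} and the usual bootstrap.

We work on $\Omega=(y_-,y_+)\times(\mathbb R/T\mathbb Z)$ with a metric
\begin{equation}\label{metric}
g=P(y)\,(c\,dy^2+2b\,dy\,d\theta+a\,d\theta^2),\qquad ac-b^2=1,\qquad P=e^{\ell}.
\end{equation}
From now on $\nabla$, $\Delta$, integrals and Sobolev norms of functions refer to the flat coordinates $(y,\theta)$, and $\|\cdot\|_r$ is the $L^r$ norm. A bar denotes the mean in $\theta$, and $\Pi\psi=\psi-\bar\psi$. ``Mean zero'' means $\bar\psi\equiv0$, and $\partial_\theta^{-1}$ is the mean zero primitive.

The solenoidal fields in $H^1_0$ are the fields ${\bf w}_\chi=P^{-1}(\chi_y\partial_\theta-\chi_\theta\partial_y)$ with
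\[
\chi\in\cV:=\{\chi\in H^2(\Omega):\nabla\chi=0\text{ on }\partial\Omega\}.
\]
We put $[\chi]=\chi(y_+)-\chi(y_-)$. The vorticity of ${\bf w}_\psi$ is $P^{-1}\cD\psi$, where
$\cD\psi=(a\psi_y-b\psi_\theta)_y+(c\psi_\theta-b\psi_y)_\theta$. With $\{\psi,\chi\}=\psi_y\chi_\theta-\psi_\theta\chi_y$, define
\[
\fd(\psi,\chi)=2\int\langle\Def{\bf w}_\psi,\Def{\bf w}_\chi\rangle\,d{\rm Vol},\qquad
\fb(\psi_1,\psi_2,\chi)=\int P^{-1}\cD\psi_1\,\{\psi_2,\chi\}.
\]
The convective term of ${\bf w}_\psi$, tested with ${\bf w}_\chi$, equals $\fb(\psi,\psi,\chi)$. These formulas also apply when $\psi$ contains a multiple of $\theta$. If $a=c=1$ and $b=0$, then
\[
\fd(\psi,\chi)=\int P^{-1}(\os\psi\,\os\chi+\oex\psi\,\oex\chi),\qquad
\os\psi:=\psi_{yy}-\ell'\psi_y-\psi_{\theta\theta},\quad \oex\psi:=2\psi_{y\theta}-\ell'\psi_\theta .
\]

\subsection{Parameters and weighted norms}
The construction depends on a small $\kappa>0$. Set
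\[
L=\log^2\kappa,\quad \alpha=e^{-L},\quad \tau_0=\alpha^2\kappa^2,\quad R=\tfrac32\log\tfrac1\kappa,\quad m(y)=e^{-\kappa y},\quad T=\frac{2\pi}k,
\]
where $k\in[\frac34\kappa,\frac45\kappa]$ will be chosen below. We write $X\lesssim Y$, $X\lL Y$ and $X\lk Y$ for
\[
X\le CY,\qquad X\le CL^CY,\qquad X\le C\kappa^{-C}Y,
\]
respectively, with $C$ independent of $\kappa$, $k$ and the functions involved. The symbols $\approx$ and $O$ refer to $\lesssim$, and $O_\kappa$ refers to $\lk$. A quantity is $o(1)$ if it tends to zero with $\kappa$, uniformly in everything else. Thus $\kappa^\gamma L^C=o(1)$ and $\alpha^\gamma\kappa^{-C}=o(1)$ for every $\gamma>0$. All statements hold for $\kappa$ small enough.

Fix a smooth even function $\ell$ with $|\ell'|\le2$ and with higher derivatives bounded independently of $\kappa$, such that
\[
P=\cosh 2y\ \text{ on }[0,R-1],\qquad \ell'=-2\ \text{ on }[R+1,\infty),
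\]
and $P$ increases on $[0,R]$ and decreases afterwards. Then $\max P\approx\kappa^{-3}$. We call $K=\{|y|\le R+1\}$ the \emph{core}, and the two components of its complement the \emph{ends}. Note that
\begin{equation}\label{neck}
\int_{|y|\le R+2}\frac{dy}P=\frac\pi2+o(1),\qquad \int_K\frac{\ell'^2}P\,dy=\pi+o(1).
\end{equation}
Finally, put $d=\min(1,y-y_-,y_+-y)$ and
\[
\|F\|_P=\|P^{-1/2}F\|_2,\qquad |\chi|_*=\|\nabla\chi\|_P+\|\nabla^2\chi\|_P,\qquad \|\psi\|_*=\|\psi\|_P+|\psi|_* .
\]
For $\psi\in H^2_0(\Omega)$, the Hardy and Sobolev inequalities give
\begin{equation}\label{hardy}
\|\psi/d^2\|_P+\|\nabla\psi/d\|_P+\|P^{-1/2}\nabla\psi\|_4+\|P^{-1/2}\psi/d\|_\infty\lesssim\|\psi\|_* .
\end{equation}

\section{Construction of the metric and of the data}\label{sec:con}

\subsection{The metric and the rotating flow}
We look for ${\bf v}=U(y)\partial_\theta={\bf w}_\Psi$, so that $\Psi'=PU$. Let $\zeta_0$ be a cutoff supported in $(-R,R)$, equal to $1$ on $[1-R,R-1]$, with bounded derivatives. For $\lambda\in[0,3]$ put $f=\lambda\alpha m\zeta_0$, and in \eqref{metric} take
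\begin{equation}\label{abc}
a=1+\frac{f\cos k\theta}{PU},\qquad b=\frac{f'\sin k\theta}{kPU},\qquad c=\frac{1+b^2}a .
\end{equation}
Then $\cD\Psi=\Psi''$ does not depend on $\theta$. Hence $\fb(\Psi,\Psi,\cdot)=0$, that is, ${\bf v}$ is a steady Euler flow.

\begin{lem}\label{lemU}
For each $k\in[\frac34\kappa,\frac45\kappa]$ there are $\lambda$, numbers $y_\pm$ and a smooth function $U\approx d$ on $[y_-,y_+]$ such that
\begin{equation}\label{meaneq}
\fd(\Psi,\chi)+\fb(\Psi,-\kappa\theta,\chi)=0\quad\text{for all }\chi=\chi(y)\in\cV .
\end{equation}
Moreover $\pm y_\pm\approx L$ and $P(y_\pm)\approx\tau_0$. On $|y|\le R+2$ we have $mU=1+O_\kappa(\alpha^2)$ in each $C^j$ norm. In the ends, with $r=e^{|y-y_\pm|}$,
\begin{equation}\label{ends}
P=P(y_\pm)r^2,\qquad mU=C_\pm(1-r^{-2\pm\kappa}),\qquad C_\pm=1+O_\kappa(\alpha^2).
\end{equation}
The numbers $y_\pm$, and the function $U'/U$ on $|y|\ge R$, do not depend on $k$.
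\end{lem}

\begin{proof}
Let $\psi,\chi\in\cV$ depend only on $y$, with $\psi'=PX$ and $\chi'=P\tilde X$. The Lie derivative of $g$ along $X\partial_\theta$ is $X\partial_\theta g+2PX'\,dy\,(b\,dy+a\,d\theta)$. Therefore
\begin{equation}\label{meanform}
\fd(\psi,\chi)+\fb(\psi,-\kappa\theta,\chi)
=T\!\int P\big[\,\overline{a^2}X'\tilde X'+B_1(X\tilde X)'+B_2X\tilde X-\kappa X\tilde X'\big]dy,
\end{equation}
where
\[
B_1=\overline{ab_\theta-ba_\theta}=\frac{ff'}{(PU)^2},\qquad
B_2=\overline{b_\theta^2-a_\theta c_\theta}=\frac{f'^2+k^2f^2}{2(PU)^2}+O_\kappa(\alpha^3),
\]
and $\overline{a^2}=1+O_\kappa(\alpha^2)$, provided $U\approx1$ on the core. Thus \eqref{meaneq} follows from the system
\begin{equation}\label{ode}
\tau=P\big(\overline{a^2}U'+B_1U-\kappa U\big),\qquad \tau'=P(B_1U'+B_2U).
\end{equation}
Solve it with $mU=1$ and $\tau=\tau_0$ at $y=-R$. As long as $|mU-1|+|\tau|\le\frac12$ in $[-R,R]$, we get first $\tau=O_\kappa(\alpha^2)$ and then $(mU)'=O_\kappa(\alpha^2)$. So the solution exists on $[-R,R]$, and $mU=1+O_\kappa(\alpha^2)$ there, also in $C^j$ by differentiation. Since
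\[
2\kappa ff'+f'^2+k^2f^2=(f'+\kappa f)^2-(\kappa^2-k^2)f^2,
\]
we obtain
\begin{align*}
\tau(R)-\tau_0&=\frac{\lambda^2\alpha^2}2\int\frac{m^3}P\big(\zeta_0'^2-(\kappa^2-k^2)\zeta_0^2\big)dy+O_\kappa(\alpha^3)\\
&=-\Big(\frac\pi4\lambda^2\Big(1-\frac{k^2}{\kappa^2}\Big)+o(1)\Big)\tau_0 .
\end{align*}
Here we used $\int\zeta_0'^2/P\lesssim\kappa^3$. For $\lambda=3$ the last bracket exceeds $5/2$. By continuity, some $\lambda\in(0,3)$ gives $\tau(R)=-\tau_0\,(mU)(R)$.

For $|y|\ge R$ the system says that $\tau$ is constant and $(mU)'=m\tau/P$. Since $\tau$ is positive on the left and negative on the right, $mU$ decreases outwards on both sides. It vanishes at points $y_\pm$ where $P\approx\tau_0$, and integration gives \eqref{ends}. The values of $U'/U$ at $\pm R$ depend only on $\kappa$, which proves the last assertion.
\end{proof}

In particular $m=1+O(\kappa L)$ on $\Omega$, and the derivatives of $U$ are bounded.

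\subsection{The linearized Euler operator}
Put $V=(\Psi''/P)'/U$ and $H=\cD-V$, so that $|V|\lesssim1/d$. If $\psi=0$ on $\partial\Omega$ and $\chi\in\cV$, integration by parts gives
\[
\ft(\psi,\chi):=\fb(\Psi,\psi,\chi)+\fb(\psi,\Psi,\chi)=\int U\chi_\theta\,H\psi .
\]

\begin{lem}\label{lemH}
One can choose $k$ so that $\Pi H$ is an isomorphism between the mean zero subspaces of $H^2\cap H^1_0$ and $L^2$, with $\|\xi\|_{H^{j+2}}\lk\|\Pi H\xi\|_{H^j}$ for each fixed $j\ge0$.
\end{lem}

\begin{proof}
By Lemma \ref{lemU}, $V=V_0+O_\kappa(\alpha^2)$ with $V_0$ independent of $k$. Hardy's inequality gives $-\partial_y^2+V_0\ge-\frac12\partial_y^2-C$ under Dirichlet conditions. Hence this operator has $O(L)$ eigenvalues $\lambda_i\le1$. The values of $k^2$ for which $|\lambda_i+n^2k^2|<\kappa^3$ for some $i$ and some integer $n\ge1$ form a set of measure $O(L\kappa^3)=o(\kappa^2)$. Choose $k^2$ outside this set.

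Then $\Delta-V_0$ has an inverse of norm at most $\kappa^{-3}$ on mean zero $L^2$ functions. By the elliptic estimate, this inverse has norm $O_\kappa(1)$ into $H^2$. The difference $\Pi H-(\Delta-V_0)$ has norm $O_\kappa(\alpha)$ from $H^2$ to $L^2$, which proves the case $j=0$. The projection $\Pi$ commutes with derivatives and with functions of $y$, and $\|V\xi\|_{H^j}\lesssim\|\xi\|_{H^{j+1}}$ by Hardy's inequality. So the usual difference quotient argument gives the other cases.
\end{proof}

This value of $k$ is fixed from now on.

\subsection{The boundary datum and the force}
For $\Theta=-\kappa\theta+\psi_A$ define
\[
\fa(\psi,\chi)=\fd(\psi,\chi)+\fb(\psi,\Theta,\chi)+\fb(\Theta,\psi,\chi).
\]

\begin{lem}\label{lemA}
There is a smooth mean zero function $\psi_A$, vanishing on $\partial\Omega$ and of size $O_\kappa(\alpha)$ in each $C^j$, such that $\fa(\Psi,\chi)=0$ for all $\chi\in\cV$.
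\end{lem}

\begin{proof}
First take $\psi_A=0$. By \eqref{meaneq}, $\fa(\Psi,\chi)=\fa(\Psi,\Pi\chi)$. Only the $\theta$-dependent part of the metric contributes to this. Hence it equals $\int S\chi$, with $S$ smooth, of mean zero, supported in $K$ and of size $O_\kappa(\alpha)$. A nonzero $\psi_A$ adds $\ft(\psi_A,\chi)$. So it suffices to solve $\Pi H\psi_A=U^{-1}\partial_\theta^{-1}S$ by Lemma \ref{lemH}.
\end{proof}

Our data are
\begin{equation}\label{data}
{\bf A}={\bf w}_\Theta,\qquad {\bf a}={\bf A}|_{\partial\Omega},\qquad
{\bf f}_\varepsilon={\bf L}{\bf A}+\nabla_{\bf A}{\bf A}+\varepsilon T^{-1}\operatorname{grad}\theta,\qquad|\varepsilon|\le\alpha^2 .
\end{equation}
They are smooth. The two boundary fluxes are $\pm\kappa T$, where $7<\kappa T<9$, so \eqref{flux} holds. A field ${\bf A}+{\bf w}_\Phi$ with $\Phi\in\cV$ is a weak solution if and only if
\begin{equation}\label{eqPhi}
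\fa(\Phi,\chi)+\fb(\Phi,\Phi,\chi)=\varepsilon[\chi]\qquad\text{for all }\chi\in\cV .
\end{equation}
In particular, $\Phi=t\Psi$ is a solution if and only if $\varepsilon=0$.

Let $\fa_0$ be the form obtained from $\fa$ by setting $a=c=1$ and $b=\psi_A=0$. After an integration by parts, for $\psi,\chi\in\cV$,
\begin{equation}\label{a0}
\begin{gathered}
\fa_0(\psi,\chi)=\int P^{-1}\big[(\os\psi-\kappa\psi_y)\,\os\chi+(\oex\psi-\kappa\psi_\theta)\,\oex\chi\big],\\
|(\fa-\fa_0)(\psi,\chi)|\lk\alpha|\psi|_*|\chi|_* .
\end{gathered}
\end{equation}
The form $\fa_0$ does not couple functions of $y$ with mean zero functions.

\section{A priori estimates for the nonlinear problem}\label{sec:apriori}

\subsection{Decomposition of a solution and preliminary lemmas}
Let $\Phi$ be any solution of \eqref{eqPhi}. After adding a constant, write
\[
\Phi=t\Psi+\psi,\quad \psi\in H^2_0(\Omega),\qquad \varphi=\Pi\psi,\qquad \bar\psi'=z\Psi' .
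\]
All these functions are smooth, and
\begin{equation}\label{eq}
\fa(\psi,\chi)+t\,\ft(\psi,\chi)+\fb(\psi,\psi,\chi)=\varepsilon[\chi]\qquad\text{for all }\chi\in\cV .
\end{equation}
We measure $\psi$ by
\[
E=\bar E+\|\os\varphi\|_P^2+\|\oex\varphi\|_P^2,\qquad \bar E=T\int PU^2z'^2\,dy .
\]
The Korn type inequalities of Lemma \ref{korn} apply to $\varphi$, and will be used throughout. For the mean part, the Cauchy--Schwarz inequality and $\int z\Psi'\,dy=0$ give
\begin{equation}\label{z}
|z(y)-z(\pm R)|\lesssim\Big(\frac{\bar E}{TPd}\Big)^{1/2}\ \ (\pm y\ge0),\qquad |z(\pm R)|\lesssim\Big(\frac{\bar E}T\Big)^{1/2}.
\end{equation}
Together with Hardy's inequality and Lemma \ref{korn}, this yields
\begin{equation}\label{equiv}
\sqrt E\lesssim\|\psi\|_*\lk\sqrt E .
\end{equation}
Put $\sigma=\os\bar\psi-\kappa\bar\psi'=Pm^{-1}(mUz)'$. We have
\[
\int\frac Pm\big((mUz)'\big)^2dy=\int PmU^2z'^2\,dy-\int\Big(\frac Pm(mU)'\Big)'mUz^2\,dy .
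\]
The coefficient in the last integral is $O_\kappa(\alpha^2)$ and is supported in $K$. Hence
\begin{equation}\label{sigma}
\|\sigma\|_P^2=(1+o(1))\bar E .
\end{equation}

For $w=w(y)$, let $\chi_w\in\cV$ be a primitive of $w\Psi'$. By \eqref{abc},
\begin{equation}\label{couple}
\Pi H\bar\psi=z'f\cos k\theta .
\end{equation}
Insert $X=Uz$ and $\tilde X=Uw$ in \eqref{meanform}, use \eqref{ode}, and add the contribution of $\psi_A$. This gives
\begin{equation}\label{mm}
\begin{gathered}
\fa(\bar\psi,\chi_w)=\int z'(\beta_1w'+\beta_2w)\,dy,\\
\beta_1=TPU^2\,\overline{a^2},\qquad\beta_2=\kappa TPU^2-fU\!\int_0^T\!\partial_\theta\psi_A\cos k\theta\,d\theta .
\end{gathered}
\end{equation}
Thus $\beta_2/\beta_1-\kappa$ is supported in $K$ and is $O_\kappa(\alpha^2)$ in each $C^j$.

Since $\fa_0(\varphi,\chi_w)=0$, the quantity $\fa(\varphi,\chi_w)$ consists of terms with coefficients $O_\kappa(\alpha)$ supported inside $K$, and of $-\int wU(\cD\varphi\,\partial_\theta\psi_A+\varphi_\theta\,\cD\psi_A)$. Integrating by parts, we get
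\begin{equation}\label{fm}
\begin{gathered}
|\fa(\varphi,\chi_w)|\lk\alpha\|w\|_{H^2}\big(\|\varphi\|_2+\|\nabla\varphi\|_{L^2(K)}\big),\\
\fa(\varphi,\chi_w)=\int S_w\varphi,\qquad \|S_w\|_2\lk\alpha\|w\|_{H^3},
\end{gathered}
\end{equation}
where $S_w$ has mean zero and depends linearly on $w$.

The first lemma says that fast rotation makes $\Pi H\psi$ small in a weak norm.

\begin{lem}\label{dual}
If $\xi\in H^2\cap H^1_0$ has mean zero, then $|t\int\psi H\xi|\lk(\sqrt{|t|E}+E)\|\xi\|_{H^2}$.
\end{lem}

\begin{proof}
For $|t|\le1$ this follows from \eqref{equiv}. Let $|t|\ge1$, $\|\xi\|_{H^2}=1$ and $\Xi=\partial_\theta^{-1}\xi$. Both $\nabla\Xi$ and $\partial_\theta\nabla\Xi$ are $O_\kappa(1)$ in $H^1$, so $|\nabla\Xi|+|\Xi|/d\lk1$.

In each end take the point $y_*$ where $|t|Pd^3=1$. Let $\zeta(y)$ vanish between $y_*$ and the boundary, and rise to $1$ over a length $d(y_*)$. For $\chi=\zeta\Xi/U$ we have
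\[
|\nabla\chi|\lk1/d,\qquad |\chi|_*\lk (Pd^3)(y_*)^{-1/2}=|t|^{1/2}.
\]
So $|\fa(\psi,\chi)|\lk\sqrt{|t|E}$, and $|\fb(\psi,\psi,\chi)|\lk E$ by \eqref{hardy}. Also $\|\xi(y,\cdot)\|_2\lesssim d$, whence $\|\sqrt P(1-\zeta)\xi\|_2\lesssim|t|^{-1/2}$. Therefore
\[
\Big|\ft(\psi,\chi)-\int\psi H\xi\Big|=\Big|\int(1-\zeta)\xi H\psi\Big|\lk\sqrt{E/|t|}.
\]
Since $[\chi]=0$, the claim follows from \eqref{eq}.
\end{proof}

\begin{lem}\label{lemW}
There is a function $W(y)=1+O(\kappa L)$, with $W'/W+\kappa$ supported in $K$ and of size $O_\kappa(\alpha^2)$ in $C^1$, such that
\begin{equation}\label{W}
\begin{gathered}
|\fa(\psi,\chi_W)|\lk\alpha\sqrt E,\qquad |t\,\fa(\psi,\chi_W)|\lk\alpha\big(\sqrt{|t|E}+E\big),\\
\fa(\psi,\chi_{Wz})=\bar E+o(E).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Put $\xi_w=(\Pi H)^{-1}S_w$, and consider the linear equation
\[
\beta_1W'+\beta_2W=f\int_0^T\xi_W\cos k\theta\,d\theta,\qquad W(0)=1 .
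\]
Its right side, divided by $\beta_1$, is an operator of norm $O_\kappa(\alpha^2)$ from $H^3$ to $H^2$. So iteration gives a solution with the stated size. By \eqref{couple}--\eqref{fm}, $\fa(\psi,\chi_W)=\int\psi H\xi_W$, and $\|\xi_W\|_{H^2}\lk\alpha$. This gives the first bound, and Lemma \ref{dual} gives the second. Finally,
\[
\fa(\bar\psi,\chi_{Wz})=\int\beta_1Wz'^2\,dy+\int zz'(\beta_1W'+\beta_2W)\,dy=\bar E+o(E),
\]
and $\fa(\varphi,\chi_{Wz})=O_\kappa(\alpha)E$ by \eqref{a0}.
\end{proof}

Lemmas \ref{lemU} and \ref{lemW} and formula \eqref{sigma} also show that
\begin{equation}\label{WU}
|P(WU)'|\lk\alpha^2,\qquad \|P(WU)'\|_P^2\lesssim T\tau_0,\qquad \|P(WUz)'\|_P^2\lesssim E .
\end{equation}
For the second bound, note that $P(WU)'=O(\tau_0)$ in the ends.

\subsection{The distance from a solution to the line $\mathbb R\Psi$}

\begin{lem}\label{global}
Every solution of \eqref{eqPhi} satisfies $E\lk\alpha^2(1+|t|)$.
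\end{lem}

\begin{proof}
We may assume $E>0$. We construct a test function which is locally a function of $\Phi$, so that the nonlinear term vanishes. Put
\[
Z=t+z,\qquad Z_\pm=Z(\pm R),\qquad Q=\bar\Phi'=PUZ,\qquad h=\sqrt{TE},\qquad\varphi_0=\varphi(0,\cdot).
\]
Let $\Lambda=L^{N}$, with $N\ge2$ fixed so large that the powers of $L$ in Lemma \ref{korn} are $o(\Lambda)$.

\smallskip
$\bullet$ \textbf{The test function.}
The sets
\[
I_\pm=\{y:\ \pm y\ge0,\ \sqrt P\,d\,|Z_\pm|\ge h/\Lambda\}
\]
are compact intervals, possibly empty. By \eqref{z}, $Z$ oscillates by $O(h/T)$ on $K$. We distinguish two cases.
\begin{itemize}
\item[(i)] If $|Z(0)|\ge h\Lambda^{-4}$, we use the single interval $I=\operatorname{conv}(I_-\cup I_+)$. It contains $\{|y|\le R+3\}$.
\item[(ii)] Otherwise we use each nonempty $I_\pm$ as an interval $I$. On these, $\sqrt P\gtrsim\Lambda^3$.
\end{itemize}
Enlarge each $I$ to $I^*$ by adding a length $d/2$ at each endpoint. The enlarged intervals are disjoint. By \eqref{z}, $Z=(1+o(1))Z_\pm$ on $I^*$, so $\bar\Phi$ is strictly monotone there. By \eqref{k3}, over $I^*$,
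\begin{equation}\label{disp}
\frac{|\varphi|}{d\,|Q|}\lL\frac{\sqrt E}{\sqrt P\,d\,|Z|}+\frac{1_K\,h}{P|Z|},
\end{equation}
with a power of $L$ that is $o(\Lambda)$. So the left side is $o(1)$, except in case (i) on the \emph{neck} $\{y\in K:P\le\Lambda^5\}$. On the neck, $|\varphi|\lesssim\Lambda^5|Z|$.

For $y\in I^*$, let $Y_I(y,\theta)$ be the point of $I$ at which $\bar\Phi$ is closest to $\Phi(y,\theta)$. Near each end of $I^*$ it is the adjacent endpoint of $I$. We extend it by these constants to a Lipschitz function on $\Omega$.

Let $\cA$ be the set where some $Y=Y_I$ lies in the interior of $I$. On $\cA$ we have $\int_y^YQ=\varphi$, and we put $J=Q(y)/Q(Y)$. On the neck, $Y\in K$ and $P(Y)+J\lesssim\Lambda^5$. Elsewhere in $\cA$, $|Y-y|=o(d)$ and $J=1+o(1)$. A point outside $\cA$ either lies over no $I$, or lies within $o(d)$ of an endpoint. Hence, using \eqref{z},
\begin{equation}\label{Q}
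|Q|\gtrsim\sqrt P\,h\Lambda^{-4}\ \text{ on }\cA,\qquad |Q|\lesssim\sqrt P\,h\Lambda^{-1}\ \text{ outside }\cA .
\end{equation}

Set $\mu=\prod_IW(Y_I)=1+O(\kappa L)$. Locally $\mu$ is a function of $\Phi$, so $\mu\nabla\Phi$ is curl free. It vanishes on $\partial\Omega$, and therefore equals $\nabla\chi$ for some $\chi\in\cV$. Since $\{\Phi,\chi\}=0$, equation \eqref{eqPhi} gives, with $\rho=\chi-\chi_{WZ}$,
\begin{equation}\label{tested}
t\,\fa(\psi,\chi_W)+\fa(\psi,\chi_{Wz})+\fa(\psi,\rho)=\varepsilon[\chi],\qquad |[\chi]|\lk|t|+\sqrt E .
\end{equation}

\smallskip
$\bullet$ \textbf{The small terms in $\rho$.}
With $\nu=\mu/W$ and $\cR=(\mu_y-\mu W'/W)Q$, direct differentiation gives
\begin{equation}\label{rho}
\begin{split}
\os\rho&=\mu\,\os\varphi+\cR+(\nu-1)P(WUZ)'+\mu_y\varphi_y-\mu_\theta\varphi_\theta,\\
\oex\rho&=\mu\,\oex\varphi+2\mu_y\varphi_\theta .
\end{split}
\end{equation}
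We have $\nabla\mu=0$ a.e.\ outside $\cA$, and $\nabla\mu=\mu\,(W'/W)(Y)\nabla\Phi/Q(Y)$ on $\cA$. By \eqref{Q} and \eqref{k2},
\[
\big\||\nabla\mu||\nabla\varphi|\big\|_P\lL\kappa\big(\|\nabla\varphi\|_P+h^{-1}\|P^{-1/2}\nabla\varphi\|_4^2\big)=o(\sqrt E).
\]

Next we claim that
\begin{equation}\label{nu}
|t|\sqrt{\tau_0}\,\|\nu-1\|_\infty\lesssim\kappa Lh/\Lambda .
\end{equation}
We may assume $t\ne0$. Let $\gamma=h/(\Lambda|t|\sqrt{\tau_0})$. If $\gamma\gtrsim1$, use $|\nu-1|\lesssim\kappa L$. If $\gamma$ is below a small constant, then $h=o(|t|)$, we are in case (i), and $Z_\pm=(1+o(1))t$. Since $P\gtrsim\tau_0$, the complement of $I$ lies in $\{d\lesssim\gamma\}$. With \eqref{disp}, this gives $|Y-y|\lesssim\gamma$ everywhere. As $\nu=W(Y)/W(y)$, the claim follows.

By \eqref{WU}, \eqref{nu} and $\kappa T\approx1$,
\[
\|(\nu-1)P(WUZ)'\|_P\lesssim(L/\Lambda+\kappa L)\sqrt E=o(\sqrt E).
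\]

\smallskip
$\bullet$ \textbf{The term $\cR$.}
Outside $\cA$ we have $|\cR|\lesssim\kappa|Q|$. By \eqref{Q}, this region contributes $O(\kappa^2TLh^2\Lambda^{-2})=o(E)$ to $\|\cR\|_P^2$. On $\cA$,
\[
\cR=\mu\,\frac{W'}W(Y)\,J\big(Q(y)-Q(Y)+\varphi_y\big)+O_\kappa(\alpha^2)|\varphi|,
\]
and
\[
Q(Y)-Q(y)=\int_y^Y\Big(\ell'+\frac{U'}U\Big)Q+\int_y^YPUz' .
\]
The last integral is $\lL\sqrt{PE/T}$. The first is $O(|\varphi|/d)$, and for $y\in K$ it is at most $(2+o(1))|\varphi|$ in absolute value. Using \eqref{k2}, we obtain
\[
\|\cR\|_P\le(2+o(1))\,\kappa\,\|1_{\cA\cap K}J\varphi_0\|_P+o(\sqrt E).
\]
We now show that, for every $\theta$,
\begin{equation}\label{J}
\int_K1_{\cA}\frac{J^2}P\,dy\le\frac\pi2+o(1).
\end{equation}
In case (ii) this is \eqref{neck}, since $J=1+o(1)$. In case (i) we have $K\subset\cA$, and $J=(1+o(1))P(y)/P(Y)$ on $K$. Also $J=Y_y-\varphi_y/Q(Y)$. So the integral is $1+o(1)$ times
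\[
\int_K\frac{Y_y}{P(Y)}\,dy-\int_K\frac{\varphi_y}{P(Y)Q(Y)}\,dy .
\]
The first term is at most $\pi/2+o(1)$ by \eqref{neck}. The second is $\lL\sqrt E/h=T^{-1/2}$, by \eqref{Q} and because
$\sup_\theta\int P^{-1}\varphi_y^2\,dy\le2\|\varphi_y\|_P\|\varphi_{y\theta}\|_P\lL E$. This proves \eqref{J}. With \eqref{k4} it yields
\[
\|\cR\|_P\le c_0\|\oex\varphi\|_P+o(\sqrt E),\qquad c_0=\tfrac43\sqrt2<2 .
\]

\smallskip
$\bullet$ \textbf{Conclusion.}
We have $\rho_\theta=\mu\varphi_\theta$ and $\rho_y=\mu\varphi_y+(\mu-W)Q$. In case (i), $|(\mu-W)Q|\lL|\varphi|$ on $\cA$. Outside $\cA$, and everywhere in case (ii), $|Q|\lk\sqrt{PE}$. Using $\rho_{yy}=\os\rho+\ell'\rho_y+\rho_{\theta\theta}$, we conclude that $|\rho|_*\lk\sqrt E$. By \eqref{a0}, \eqref{rho} and the orthogonality of $\sigma$ and $\os\varphi$,
\[
\fa(\psi,\rho)\ge\|\os\varphi\|_P^2+\|\oex\varphi\|_P^2-c_0\big(\|\os\varphi\|_P^2+\|\sigma\|_P^2\big)^{1/2}\|\oex\varphi\|_P-o(E).
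\]
By \eqref{sigma} and \eqref{W}, it follows that $\fa(\psi,\chi_{Wz})+\fa(\psi,\rho)\ge(1-c_0/2-o(1))E$. So \eqref{tested} gives
\[
E\lk\alpha\big(\sqrt{|t|E}+E\big)+\alpha^2\big(|t|+\sqrt E\big),
\]
and the lemma follows.
\end{proof}

\section{Non-existence for the Dirichlet problem}\label{sec:non}

\subsection{Solutions of moderate amplitude}

\begin{lem}\label{small}
If $|t|\le\alpha^{-1/2}$, then $\psi=0$ and $\varepsilon=0$.
\end{lem}

\begin{proof}
By Lemma \ref{global}, $E\lk\alpha^{3/2}$. Test \eqref{eq} with $\chi=\chi_{Wz}+W\varphi$, for which $|\chi|_*+|[\chi]|\lk\sqrt E$. Up to errors $o(\sqrt E)$ in $\|\cdot\|_P$, we have $\os(W\varphi)=\os\varphi+\kappa\ell'\varphi$ and $\oex(W\varphi)=\oex\varphi$. So \eqref{a0}, \eqref{W} and \eqref{k4} give
\[
\fa(\psi,\chi)\ge E-\tfrac43\|\os\varphi\|_P\|\oex\varphi\|_P-o(E)\ge E/4 .
\]
By \eqref{WU}, $\ft(\psi,\chi)=-\int(WU)'\varphi_y\varphi_\theta+O_\kappa(\alpha)E=O_\kappa(\alpha)E$. Also $|\fb(\psi,\psi,\chi)|\lk E^{3/2}=o(E)$. Hence $\sqrt E\lk|\varepsilon|$.

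Now test with $\chi_W$. Since $[\chi_W]\ge1$ and $\ft(\psi,\chi_W)=0$, we get $|\varepsilon|\lk\alpha\sqrt E+E\lk\alpha|\varepsilon|$. Therefore $\varepsilon=0$ and $E=0$.
\end{proof}

\subsection{Solutions of large amplitude}
In this subsection $|t|\ge\alpha^{-1/2}$, so $E/|t|\lk\alpha^2$. Let $\eta(y)$ be a cutoff equal to $1$ on $K$ and supported in $|y|\le R+2$.

\begin{lem}\label{weak}
The quantity $\mathcal M=\|\psi\|_2+\|\eta\nabla\psi\|_2$ satisfies $\mathcal M^2\lk E/|t|$.
\end{lem}

\begin{proof}
Apply Lemma \ref{dual} to $\xi=(\Pi H)^{-1}\varphi$. By \eqref{couple} and an integration by parts, $|\int\bar\psi H\xi|\lk\alpha\mathcal M\|\varphi\|_2$. Thus
\begin{equation}\label{w1}
\|\varphi\|_2\lk\sqrt{E/|t|}+\alpha\mathcal M .
\end{equation}

Next test \eqref{eq} with $\chi=\eta^2U^{-1}\partial_\theta^{-1}\varphi$. As in Lemma \ref{dual}, $|\nabla\chi|\lk\eta\sqrt E$. So $|\fa(\psi,\chi)|\lk E$ and $|\fb(\psi,\psi,\chi)|\lk E\mathcal M$. Moreover,
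\[
\ft(\psi,\chi)=\int\eta^2\varphi H\psi=-\|\eta\nabla\varphi\|_2^2+O(\|\varphi\|_2^2)+O_\kappa(\alpha)\mathcal M^2 .
\]
Therefore
\begin{equation}\label{w2}
\|\eta\nabla\varphi\|_2^2\lk\|\varphi\|_2^2+\alpha\mathcal M^2+(1+\mathcal M)E/|t| .
\end{equation}

For the mean part, take $w\in H^2(y_-,y_+)$ with $[\chi_w]=0$, and test with $t\chi_w+w\psi$. The terms $t\,\ft(\psi,w\psi)$ and $t\,\fb(\psi,\psi,\chi_w)$ cancel, leaving
\[
t\,\fa(\psi,\chi_w)+\fa(\psi,w\psi)=\int P^{-1}w'\psi\psi_\theta\,\cD\psi .
\]
On unit squares, $\|\psi\|_\infty\|\nabla\psi\|_2\lesssim\|\psi\|_2\|\psi\|_{H^2}$. Hence $\|\psi\psi_\theta\|_P\lesssim\mathcal M\|\psi\|_*$. By \eqref{fm},
\begin{equation}\label{w3}
|\fa(\bar\psi,\chi_w)|\lk\big(\alpha\mathcal M+(1+\mathcal M)E/|t|\big)\|w\|_{H^2}.
\end{equation}
Given a smooth $F(y)$, let $F_0$ be its average with respect to $\Psi'dy$, and solve
\[
\beta_1w'+\beta_2w=-\int_{y_-}^y(F-F_0)\Psi',\qquad[\chi_w]=0 .
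\]
The side condition can be met because the homogeneous equation has a positive solution. Both $\beta_1$ and the right side vanish to second order at $y_\pm$. Hardy's inequality and \eqref{ends} give $\|w\|_{H^2}\lk\|F\|_2+\|F'\|_{L^2(d<1)}$. By \eqref{mm}, $\fa(\bar\psi,\chi_w)=\int\bar\psi'F\,dy$. Choosing $F=\eta^2\bar\psi'$, and then $F'=\bar\psi$, we deduce from \eqref{w3} that
\[
\|\bar\psi\|_2+\|\eta\bar\psi'\|_2\lk\alpha\mathcal M+(1+\mathcal M)E/|t| .
\]
Combine this with \eqref{w1} and \eqref{w2}, and absorb the terms containing $\mathcal M$.
\end{proof}

Let $\cL$ be the fourth order operator defined by $\fa(\psi,\chi)=\int\chi\,\cL\psi$ for $\chi\in C_c^\infty(\Omega)$.

\begin{lem}\label{large}
If $|t|\ge\alpha^{-1/2}$, then $\psi=0$ and $\varepsilon=0$.
\end{lem}

\begin{proof}
Put
\[
\delta=\min\big(1,(|t|\tau_0)^{-1/2}\big),\qquad \vartheta=\frac{\|\psi\|_*}{|t|\sqrt{\tau_0}\,\delta}.
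\]
Since $\|\psi\|_*\lk\alpha|t|^{1/2}$, we have $\vartheta\lk\alpha+|t|^{-1/2}\lesssim\alpha^{1/4}$. Let $\Sigma=\{d<\delta\}$.

\smallskip
$\bullet$ \textbf{Regularity in $\Sigma$.}
We use the local estimates for the clamped bilaplacian \cite{ADN}. If $\psi=\psi_y=0$ on one side of a square, then, on a smaller square away from the other three sides,
\[
\|\psi\|_{W^{j+4,r}}\le C\big(\|\Delta^2\psi\|_{W^{j,r}}+\|\psi\|_{H^2}\big),\qquad j=-2,-1,0,\quad 2\le r<\infty .
\]
Near $\partial\Omega$, equation \eqref{eq} reads
\[
P\cL\psi=tPU\partial_\theta H\psi+P\{\psi,P^{-1}\Delta\psi\},
\]
where $P\cL$ is $\Delta^2$ plus lower order terms with bounded smooth coefficients. Rescale a boundary square of side $4\delta$ to unit size. Since $|t|\tau_0\delta^2\le1$, all coefficients remain bounded, with their derivatives. The rescaled $H^2$ norm of $\psi$ is $\lesssim\delta\sqrt{\tau_0}\|\psi\|_*=o(1)$. The quadratic term is a sum of derivatives of order at most two of expressions quadratic in $\nabla\psi$. So we may bound $\psi$ successively in $W^{2,4}$, $H^3$ and $H^4$ by a constant times its $H^2$ norm. Scaling back and summing, we obtain
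\begin{equation}\label{reg}
\|P\cL\psi\|_{L^2(\Sigma)}\lesssim\delta^{-2}\sqrt{\tau_0}\,\|\psi\|_*,\qquad
|\psi|\lesssim d^2\delta^{-1}\sqrt{\tau_0}\,\|\psi\|_*\ \text{ in }\Sigma .
\end{equation}
Using \eqref{hardy} outside $\Sigma$, we conclude that
\begin{equation}\label{point}
|\psi|\lesssim\vartheta\,|t|Pd^2\quad\text{in }\Omega .
\end{equation}

\smallskip
$\bullet$ \textbf{A nonlinear quotient.}
Define $G$ on the range of $\Psi$ by $G'(\Psi)=1/U$. Then $\partial_yG(\Psi)=P$ and $|G^{(j)}(\Psi)|\lesssim d^{-1}(Pd^2)^{1-j}$ for $1\le j\le4$. By \eqref{point}, the same bounds hold at $\Psi+\lambda\psi/t$ for $0\le\lambda\le1$. Put
\[
\chi=t\big(G(\Phi/t)-G(\Psi)\big)=q+\varrho,\qquad q=\frac\psi U,\qquad
\varrho=\frac{\psi^2}t\int_0^1(1-\lambda)G''\Big(\Psi+\frac{\lambda\psi}t\Big)d\lambda .
\]
With $D_1=|\nabla\psi|/d+|\psi|/d^2$ and $D_2=|\nabla\psi|+|\nabla^2\psi|$, differentiation and \eqref{point} give
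\begin{equation}\label{rem}
\frac{|\varrho|}{d^2}+\frac{|\nabla\varrho|}d\lesssim\frac{D_1^2}{|t|Pd},\qquad
|\nabla^2\varrho|\lesssim\frac{D_1^2+D_2|\psi|/d^2}{|t|Pd}.
\end{equation}
The function $\chi$ is Lipschitz and vanishes on $\partial\Omega$. Multiplying the differential equation by $\chi$ therefore gives $\int\chi\cL\psi+\fb(\Phi,\Phi,\chi)=0$. Now $\{\Phi,\chi\}=tP\psi_\theta$, and $\cD\Psi$ does not depend on $\theta$. Hence
\[
\fb(\Phi,\Phi,\chi)=t\int\psi_\theta\,\cD\psi=\frac t2\int\big(a_\theta\psi_y^2-2b_\theta\psi_y\psi_\theta+c_\theta\psi_\theta^2\big).
\]
By Lemma \ref{weak},
\begin{equation}\label{upper}
\Big|\int\chi\,\cL\psi\Big|\lk\alpha|t|\mathcal M^2\lk\alpha\|\psi\|_*^2 .
\end{equation}

\smallskip
$\bullet$ \textbf{Conclusion.}
Lemma \ref{weak} also gives $\|\psi(0,\cdot)\|_2\lesssim\mathcal M\lk\alpha^{1/4}\|\psi\|_*$. So Lemma \ref{wall} applies:
\begin{equation}\label{lower}
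\mathcal N^2:=\|\psi\|_*^2+\|\sqrt d\,\nabla^2q\|_P^2\lL\int q\,\cL\psi,\qquad \|P^{-1/2}D_1\|_4\lesssim\mathcal N .
\end{equation}
It remains to bound $\int\varrho\,\cL\psi$. Let $\zeta(y)$ be a cutoff equal to $0$ for $d\le\delta/2$ and to $1$ outside $\Sigma$. By \eqref{reg} and \eqref{rem},
\[
\Big|\int(1-\zeta)\varrho\,\cL\psi\Big|\lesssim\frac{\|\psi\|_*}{\delta^2\sqrt{\tau_0}}\cdot\frac\delta{|t|}\|P^{-1/2}D_1\|_4^2\lesssim\vartheta\mathcal N^2 .
\]
Since $D_2\lesssim d|\nabla^2q|+D_1$, we have $D_2^2\lesssim d^2|\nabla^2q|^2+D_1D_2$. So \eqref{point} and \eqref{rem} give
\[
|\fa(\psi,\zeta\varrho)|\lesssim\vartheta\|\sqrt d\,\nabla^2q\|_P^2+\int_{d\ge\delta/2}\frac{D_2D_1^2}{|t|P^2d}\lesssim\vartheta\mathcal N^2 .
\]
Together with \eqref{upper} and \eqref{lower}, this yields $\mathcal N^2\lk\alpha^{1/4}\mathcal N^2$. Hence $\psi=0$, and \eqref{eq} gives $\varepsilon=0$.
\end{proof}

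\subsection{The main result}

\begin{thm}\label{main}
Let $M$ be a smooth closed surface, and let $\overline\Omega\subset M$ be a smoothly embedded closed annulus. There exist a smooth metric on $M$, a number $\varepsilon_0>0$, and smooth vector fields ${\bf A},{\bf v},{\bf f}_0,{\bf h}$ on $\overline\Omega$ with the following properties. The fields ${\bf A}$ and ${\bf v}$ are solenoidal, ${\bf v}\not\equiv0$, and ${\bf v}=0$ on $\partial\Omega$. The datum ${\bf a}={\bf A}|_{\partial\Omega}$ satisfies \eqref{flux}. For problem \eqref{NS} with this datum and with ${\bf f}={\bf f}_0+\varepsilon{\bf h}$:
\begin{itemize}
\item[(i)] if $0<|\varepsilon|\le\varepsilon_0$, there is no weak solution;
\item[(ii)] if $\varepsilon=0$, the set of weak solutions is $\{{\bf A}+t{\bf v}:t\in\mathbb R\}$.
\end{itemize}
\end{thm}

\begin{proof}
Fix a sufficiently small $\kappa$. Identify $\overline\Omega$ with the cylinder of Section \ref{sec:con}, and extend the metric \eqref{metric} smoothly to $M$. Take the data \eqref{data}, with ${\bf v}={\bf w}_\Psi$, ${\bf h}=T^{-1}\operatorname{grad}\theta$ and $\varepsilon_0=\alpha^2$. Every weak solution has the form ${\bf A}+{\bf w}_\Phi$, where $\Phi$ solves \eqref{eqPhi}. Lemmas \ref{small} and \ref{large} force $\varepsilon=0$ and ${\bf w}_\Phi=t{\bf v}$. Conversely, $t\Psi$ solves \eqref{eqPhi} for $\varepsilon=0$, by Lemma \ref{lemA} and $\fb(\Psi,\Psi,\cdot)=0$.
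\end{proof}

\begin{rem}\rm
The fields in (ii) also solve \eqref{NS} on the product of $\Omega$ with a flat torus. So in every dimension greater than one there are smooth data satisfying \eqref{flux} whose solution set is unbounded in $H^1$. In dimension three, the domain is diffeomorphic to the region between two nested tori in $\mathbb R^3$. Consequently, no proof of the a priori estimate for the three-dimensional Leray problem can work for all metrics. We do not assert non-existence on these products.
\end{rem}

\begin{rem}\rm
On a surface with Gauss curvature $\mathcal K$, the total head $\mathcal H=p+|{\bf u}|^2/2$ of an unforced flow with vorticity $\omega$ satisfies
\[
\Delta_g\mathcal H-\langle{\bf u},\operatorname{grad}\mathcal H\rangle=\omega^2-2\mathcal K|{\bf u}|^2+2\operatorname{div}(\mathcal K{\bf u}).
\]
Our metric has $\mathcal K>0$ on parts of the two bulges. This is where the maximum principle used in \cite{KPR} is lost.
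\end{rem}

\appendix

\section{Korn type inequalities}

\begin{lem}\label{korn}
Let $\psi\in H^2_0(\Omega)$ be smooth. Put $E_0=\|\os\psi\|_P^2+\|\oex\psi\|_P^2$ and $\psi_0=\psi(0,\cdot)$. Then
\begin{equation}\label{k1}
\|\psi\|_*\lL\sqrt{E_0}+\|\psi_0\|_2 .
\end{equation}
If $\psi$ has mean zero, then also
\begin{gather}
|\psi|_*+\|(\psi-1_K\psi_0)/d\|_P+\kappa\|\psi\|_P\lL\sqrt{E_0},\label{k2}\\
|\psi|\lL d\sqrt{PE_0}+1_K\sqrt{TE_0},\label{k3}\\
\kappa\max\big(\|\ell'\psi\|_P,\ \sqrt\pi\,\|\psi_0\|_2\big)\le\tfrac43\|\oex\psi\|_P+o(\sqrt{E_0}).\label{k4}
\end{gather}
\end{lem}

\begin{proof}
With $n=P^{-1/2}\psi$ we have $\oex\psi=2\sqrt P\,n_{y\theta}$. Integrating from the boundary gives
\begin{equation}\label{k5}
\|\psi_\theta(y,\cdot)\|_2\lL\sqrt{PdE_0},\qquad \|\psi_\theta\|_P+\|\psi_{y\theta}\|_P\lL\sqrt{E_0}.
\end{equation}
Moreover,
\[
\|\os\psi\|_P^2=\|P(\psi_y/P)_y\|_P^2+\|\psi_{\theta\theta}\|_P^2-2\|\psi_{y\theta}\|_P^2 .
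\]
So $\|\psi_{\theta\theta}\|_P+\|F\|_2\lL\sqrt{E_0}$, where $F(\theta)^2=\int P|(\psi_y/P)_y|^2dy$.

On the half $\pm y\ge0$, the function $\psi_y/P$ differs from its value at $\pm R$ by $O(P^{-1/2}F)$. That value is controlled by the fact that $\psi_y$ has integral $\mp\psi_0$ over this half. We obtain
\[
|\psi_y|+|\psi-1_K\psi_0|/d\lesssim\sqrt P\,\big(F+\kappa^{3/2}|\psi_0|\big).
\]
For the second term, we integrated from $0$ in the core and from $y_\pm$ in the ends. This proves \eqref{k1}.

Let now $\psi$ have mean zero. Then $\|\psi_0\|_2\lL T\sqrt{E_0}$ by \eqref{k5}, and \eqref{k2} follows. We also have $\|(\psi-1_K\psi_0)(y,\cdot)\|_2\lL d^{3/2}\sqrt{PE_0}$, where for $d<1$ we integrate $\psi_{yy}$ twice. Every mean zero function $X(\theta)$ satisfies $\|X\|_\infty^2\le2\|X\|_2\|X'\|_2$. Applying this to $\psi-1_K\psi_0$ and to $\psi_0$, and using \eqref{k5}, gives \eqref{k3}.

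Finally, $\ell'\psi=2\psi_y-\partial_\theta^{-1}\oex\psi$, and $\partial_\theta^{-1}$ has norm $1/k\le4/(3\kappa)$. This gives the first bound in \eqref{k4}. The second follows from it by \eqref{k2} and \eqref{neck}.
\end{proof}

\section{Positivity of the quotient form}

\begin{lem}\label{wall}
Let $\psi\in H^2_0(\Omega)$ be smooth, with $\|\psi(0,\cdot)\|_2\le\kappa\|\psi\|_*$. Put $q=\psi/U$ and $D_1=|\nabla\psi|/d+|\psi|/d^2$. Then \eqref{lower} holds.
\end{lem}

\begin{proof}
By \eqref{k1}, $\|\psi\|_*^2\lL E_0$. So every error of size $O(\kappa L)\|\psi\|_*^2$ is $o(E_0)$.

Let $\zeta_\pm$ be cutoffs equal to $0$ for $\pm y\le R+1$ and to $1$ for $\pm y\ge R+2$. In each end put $D=r^2-1$. Note that $1/D=O_\kappa(\alpha^2)$ where $\zeta_\pm'\neq0$. By \eqref{ends},
\[
\frac1U=\rho_0+\sum_\pm\frac{\rho_\pm\zeta_\pm}D,\qquad \rho_\pm=\frac m{C_\pm}\,\frac{r^2-1}{r^{2\mp\kappa}-1},
\]
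where $\rho_0$ and $\rho_\pm$ equal $1+O(\kappa L)$ in $C^2$. By \eqref{a0},
\begin{equation}\label{b0}
\int\rho_0\psi\,\cL\psi=\fa(\psi,\rho_0\psi)=(1+o(1))E_0 .
\end{equation}

Consider one end, drop the sign, and measure $y$ inwards from the boundary, so that $r=e^y$. All the quadratic expressions below carry the common factor $1/P(y_\pm)$, which we suppress. Put $p=\zeta\psi/D$ and $\varpi=1-r^{-2}$. Then $p=0$ at $y=0$, and $\int(p^2+|\nabla p|^2)\lesssim\|\psi\|_*^2$ by \eqref{hardy}.

The end is flat, so the viscous part of $\cL$ is $\Delta r^{-2}\Delta$. The terms of $\cL$ containing $\Theta$, and those produced by the cutoff, contribute $o(E_0)$ to $\int\rho p\,\cL\psi$. Since $r^{-2}\Delta(Dp)=\varpi\Delta p+4p_y+4p$, integration by parts gives
\begin{align*}
\int\rho p\,\cL\psi&=\int\rho\,(\varpi\Delta p+4p_y+4p)\Delta p+4\int_{y=0}\rho p_y^2\,d\theta+o(E_0)\\
&=\int\rho\varpi|\nabla^2p|^2-4\int(p_y^2+\varpi p_\theta^2)+2\int_{y=0}\rho p_y^2\,d\theta+o(E_0).
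\end{align*}
Here we used $\int\varpi(\Delta p)^2=\int\varpi|\nabla^2p|^2+4\int r^{-2}p_\theta^2$. The terms with derivatives of $\rho$ are included in the errors.

We now bound the negative term. We have $\os(Dp)=D(p_{yy}-p_{\theta\theta})+2(r^2+1)p_y$. Multiplying by $r^{-2}p_y$ and integrating, we find
\[
2\int p_y^2=\int r^{-2}\big(\os(Dp)\,p_y-p_y^2+p_\theta^2\big)\le\frac14\int r^{-2}(\os\psi)^2+\int r^{-2}p_\theta^2+o(E_0).
\]
With $n=\psi/r$ we have $|p_\theta|\le r|n_\theta|/D$. Since $D=e^{2y}-1\ge5y^2$,
\[
(2r^{-2}+4\varpi)p_\theta^2=(2+2\varpi)p_\theta^2\le\Big(\frac1{2\sinh^2y}+\frac2D\Big)n_\theta^2\le\frac9{10}\,\frac{n_\theta^2}{y^2}.
\]
Hardy's inequality gives $\int n_\theta^2/y^2\le4\int n_{y\theta}^2=\int r^{-2}(\oex\psi)^2$. Therefore
\[
4\int(p_y^2+\varpi p_\theta^2)\le\int r^{-2}\Big(\frac12(\os\psi)^2+\frac9{10}(\oex\psi)^2\Big)+o(E_0),
\]
with all integrals taken over this end. Adding both ends to \eqref{b0}, we obtain
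\[
\int q\,\cL\psi\ge\Big(\frac1{10}-o(1)\Big)E_0+\sum_\pm\frac1{2P(y_\pm)}\int\varpi|\nabla^2p_\pm|^2 .
\]
For $d<1$ we have $\varpi\approx d$ and $q=(D/U)p$, where $D/U$ is bounded in $C^2$. On $\{d=1\}$, $\|\nabla^2q\|_P\lesssim\|\psi\|_*$. This proves the first inequality in \eqref{lower}.

For the second, let $F$ be smooth on $y\ge0$ and vanish for $y\ge2$. Then
\[
\int F^4=-4\int yF^3F_y\le4\Big(\int yF^6\Big)^{1/2}\Big(\int yF_y^2\Big)^{1/2}\lesssim\Big(\int y\,(F^2+|\nabla F|^2)\Big)^2 .
\]
The last step is the embedding $H^1\subset L^6$ on $\mathbb R^2\times(\mathbb R/T\mathbb Z)$, with $y$ as the radial variable. Apply this to a cutoff of $\nabla q$ at each boundary circle, and use the ordinary Sobolev inequality elsewhere. Since $D_1\lesssim|\nabla q|+|q|/d$, Hardy's inequality in $L^4$ completes the proof.
\end{proof}

\end{document}
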